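\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FNP}{\mathsf{FNP}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\NTIME}{\mathsf{NTIME}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Rigid Matrices of Almost Linear Rank\\ From Integer Matrix Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
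Bhangale, Harsha, Paradise and Tal constructed in $\FNP$, for infinitely many $N$, binary $N\times N$ matrices that are $\Omega(N^2)$-far from rank $2^{\Omega(\log N/\log\log N)}$. We extend nondeterministic constructions to ranks as high as $N^{1-o(1)}$:
\begin{itemize}
\item There is an $\FNP$-machine that, for infinitely many $N$, outputs an $N\times N$ matrix over $\F_2$ whose rank stays above $N/2^{O(\sqrt{\log N})}$ after any $N^{3/2}/2^{O(\sqrt{\log N})}$ changes.
\end{itemize}
This gives distance $N^{2-\epsilon}/\sqrt\rho$ at every polynomial rank $\rho\le N^{1-\epsilon}$, where the classical bound is about $N^2/\rho$. We also obtain distance $\delta N^2$ at rank $2^{\Omega(\log N\log(1/\delta)/\log\log N)}$ for all $\delta$ between $1/\log N$ and a small constant. The constant end of this range is the theorem of Bhangale et al., and the other end has polynomial rank.

The proofs use no PCPs. We encode a computation as a few equations between matrices of long integers. If no rigid matrix appears, a solution can be compressed one binary digit at a time, and then checked by sums of squares at a cost that barely depends on the length of the integers.
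\end{abstract}

\section{Introduction}

A matrix over $\F_2$ is \emph{$(\Delta,\rho)$-rigid} if it differs in more than $\Delta$ entries from every matrix of rank at most $\rho$. Valiant \cite{Val} proved that an $N\times N$ matrix with $\Delta=N^{1+\epsilon}$ and $\rho=\Omega(N)$ has no linear circuit of linear size and logarithmic depth. Razborov \cite{Raz} connected the opposite regime, with $\Delta=\Omega(N^2)$ and small $\rho$, to communication complexity. Random matrices meet both requirements with room to spare, and the problem is to construct such matrices efficiently.

For a long time the best polynomial-time constructions had $\Delta=\Omega(\frac{N^2}{\rho}\log\frac N\rho)$ \cite{Fri,SSS}. Alman and Chen \cite{AC} showed that nondeterminism helps in Razborov's regime, and Bhangale, Harsha, Paradise and Tal improved their result as follows.\footnote{As in \cite{BHPT}, an $\FNP$-machine \emph{outputs a rigid matrix} on input $1^N$ if it has an accepting path and every accepting path outputs a rigid $N\times N$ matrix.}

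\begin{theorem}[\cite{BHPT}]\label{thm:BHPT}
For some $c,\delta>0$, there is an $\FNP$-machine that outputs, for infinitely many $N$, a $(\delta N^2,2^{c\log N/\log\log N})$-rigid matrix.
\end{theorem}

The rank here is $N^{o(1)}$. The limit comes from an algorithm that counts the ones in a low-rank matrix \cite{CW}, and \cite{BHPT} observe that a better one would take their argument to almost linear rank. No such algorithm is known.

\subsection{Our results}

We reach almost linear rank without a counting algorithm, at the price of a smaller distance.

\begin{theorem}\label{thm:main}
For some constant $C$, there is an $\FNP$-machine that outputs, for infinitely many $N$, a matrix over $\F_2$ that is
\[
\bigl(N^{3/2}\cdot 2^{-C\sqrt{\log N}},\; N\cdot 2^{-C\sqrt{\log N}}\bigr)\text{-rigid}.
\]
\end{theorem}

At this rank, the best distance we know of from earlier polynomial-time or $\FNP$ constructions over a fixed finite field is $N^{1+o(1)}$.

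\begin{corollary}\label{cor:main}
Fix $\alpha\in(0,1)$ and $\epsilon>0$. For infinitely many $N$, an $\FNP$-machine outputs an $(N^{2-\alpha/2-\epsilon},N^\alpha)$-rigid matrix. Moreover, for every constant $d$, the matrices of Theorem~\ref{thm:main} need $N^{1+1/(2d)-o(1)}$ wires in linear circuits of depth $d$ over $\F_2$.
\end{corollary}

The same method gives a trade-off at the other end, which contains Theorem~\ref{thm:BHPT}.

\begin{theorem}\label{thm:dense}
For some $c,\delta_0>0$, there is an $\FNP$-machine that outputs, for infinitely many $N$, a matrix over $\F_2$ that is
\[
\bigl(\delta N^2,\;2^{c\log N\cdot\log(1/\delta)/\log\log N}\bigr)\text{-rigid}
\]
for every $\delta\in[1/\log N,\delta_0]$. In particular, it is $(N^2/\log N,N^c)$-rigid.
\end{theorem}

The ideal statement would be distance $\Omega(N^2)$ at rank $\Omega(N)$, and we do not prove it. For constant $\delta$, Theorem~\ref{thm:dense} only matches Theorem~\ref{thm:BHPT}. The rank in Theorem~\ref{thm:main} is still too small for Valiant's application. Our distance stops at $N^{3/2}$ because we multiply error matrices explicitly, and our rank loses a factor $2^{O(\sqrt{\log N})}$ in Section~\ref{sec:final}.

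\subsection{Matrix systems}

In place of a PCP we use a \emph{matrix system}. This is a short list of equations, such as $X+Y=Z$ and $XY=Z$, in unknown $N\times N$ integer matrices. For a parameter $b$, the entries have $\poly(b)$ bits, and each entry carries $b$ bits of the computation. We encode $2^n$ steps by a system in which $N^2$ is smaller than $2^n$ by a fixed power of $b$. Thus it suffices to verify a solution in time close to $N^2$, which is far less than the time needed to read it.

\subsection{Matrix systems to rigid matrices}

Suppose that no matrix we can construct is rigid, and let $X$ be a $j$-bit matrix from a solution. Modulo $2$, it equals a sparse matrix plus a low-rank matrix. Lift these two to the integers, subtract them from $X$, divide by $2$, and repeat. After $j$ rounds,
\[
X=\text{sparse}+\text{low rank}+2^jH\qquad\text{over }\Z .
\]
The rank and the sparsity have grown by a factor of $j$ only. The carry matrix $H$ is arbitrary, but its entries have $O(\log N)$ bits however large $j$ is.

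Over $\Z$, an equation $XY=Z$ holds exactly when $\|XY-Z\|^2=0$. With some care, this norm expands into traces that need only sparse arithmetic and a few products of $N\times N$ Boolean matrices. We cannot compute such products in time $N^2$. We therefore use a model in which one matrix product is checked for free. The nondeterministic time hierarchy holds in this model too, and a matrix system can express the free check. We arrive at a contradiction, so one of the matrices that we tried to decompose must be rigid.

\subsection{Constructing matrix systems}

We first write the computation as a few Boolean arrays with hypercube wiring. Chinese remaindering packs $b$ bits into each integer, and an entrywise product then performs $b$ Boolean operations per entry. To move bits inside an integer, we compare it with a second packing in a different direction. Entrywise products are harmless at small rank, but they square the rank. For Theorem~\ref{thm:main} we replace them by matrix products.

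\subsection{Related work}

\paragraph{Nondeterministic constructions.}
Like \cite{AC,BHPT}, we follow Williams's method of deriving lower bounds from algorithms \cite{Wil13}. With an $\NP$ oracle, Chen, Lyu and Williams \cite{CLW} handle all large $N$ at rank $2^{(\log N)^{1-\epsilon}}$. Chen and Lyu \cite{CL} and Huang and Viola \cite{HV} bring the distance close to $N^2/2$. All these results have rank $N^{o(1)}$. Chukhin, Kulikov, Mihajlin and Smirnova \cite{CKMS} reach polynomial rank under a hardness assumption.

\paragraph{Explicit constructions.}
Constant relative distance at rank $\Omega(\log^2N)$ was obtained by Alman \cite{Alm} over $\F_3$, and by Zhou and Li \cite{ZL} over all finite fields. Cao, Qi and Wang \cite{CQW}, using a theorem of OpenAI on tensor spectra, prove that the Walsh--Hadamard matrix in characteristic other than two has constant relative distance at rank $2^{\sqrt{\log N}}$. At rank $N^\alpha$ they prove distance $N^{1+\sqrt{1-\alpha^2}-o(1)}$, and their bounds extend to other Kronecker products, over fields such as $\F_4$. Their matrices are deterministic. Our exponent $2-\alpha/2$ is larger for $\alpha>4/5$, and it tends to $3/2$ as $\alpha\to1$, whereas theirs tends to $1$. Goldreich and Tal \cite{GT} obtain distance $\Omega(N^3/(\rho^2\log N))$ for $\rho\ge\sqrt N$ from $O(N)$ random bits.

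\paragraph{Techniques.}
Sums of squares serve as deterministic zero tests in Williams \cite{Wil18}, and in the recent work of Chukhin, Gajulapalli, Golovnev and Mihajlin \cite{CGGM} over the integers. Our digit-by-digit decomposition is a form of Hensel lifting. The recursion in Lemma~\ref{lem:factor} is modelled on Dvir, Golovnev and Weinstein \cite{DGW}. Routing networks are a standard tool for short PCPs \cite{PS}, and Section~\ref{sec:final} uses the constructions of Behrend \cite{Beh} and Strassen \cite{Str}. Local decoding was applied to rigidity in \cite{AC}, and Lemma~\ref{lem:amp} is a standard type of hardness amplification (cf.\ \cite{IW}).

\subsection{Organization}

Section~\ref{sec:defs} defines matrix systems and collects our tools. Sections~\ref{sec:high} and~\ref{sec:dense} derive Theorems~\ref{thm:main} and~\ref{thm:dense} from the existence of suitable systems. Sections~\ref{sec:construct} and~\ref{sec:final} construct those systems.

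\section{Matrix systems: definitions and tools}\label{sec:defs}

\paragraph{Notation.}
Logarithms are binary. For integer matrices, $X\circ Y$ is the entrywise product, $\ip XY=\tr(X^TY)$, $\|X\|^2=\ip XX$, and $|X|$ is the largest absolute value of an entry. The all-ones matrix is $J$. We describe nondeterministic algorithms with random access, since multitape machines simulate them with polylogarithmic overhead \cite{GS}. Inequalities are meant for sufficiently large $n$.

\subsection{Hard languages}

There is a unary language in $\NTIME(2^n)\setminus\NTIME(O(2^n/n))$ \cite{Zak}. We also need a variant.

\begin{definition}
A \emph{product machine} is a nondeterministic multitape machine in which each path either rejects or ends by writing square integer matrices $A,B,C$, where $A$ and $B$ are Boolean. The path accepts if $AB=C$. Writing the matrices takes time, but this test is free.
\end{definition}

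\begin{lemma}\label{lem:hier}
Some unary language is accepted by a product machine in time $O(2^n)$, but by no product machine in time $O(2^{n-\sqrt n})$.
\end{lemma}

\begin{proof}
We repeat \v{Z}\'ak's argument. List the product machines as $M_1,M_2,\dots$, each occurring infinitely often. Put $n_1=1$ and $n_{i+1}=4^{n_i}$. On input $1^n$ with $n_i<n<n_{i+1}$, the machine $D$ spends $2^n$ steps simulating $M_i(1^{n+1})$. It copies the final triple if there is one, and rejects otherwise. On input $1^{n_{i+1}}$, it determines whether $D$ accepts $1^{n_i+1}$, by exhaustive search in time $2^{O(2^{n_i})}$, and does the opposite.

Suppose that $M$ accepts the same language in time $O(2^{n-\sqrt n})$, and take a large $i$ with $M_i=M$. Simulating $M$ costs a factor $O(n)$, so all the simulations finish. Then $D$ gives the same answer on all lengths from $n_i+1$ to $n_{i+1}$, a contradiction.
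\end{proof}

\subsection{Matrix systems}

\begin{definition}
A \emph{matrix system} of order $N$ and parameter $b$ has variables ranging over $\Z^{N\times N}$. Each variable $X$ has a \emph{length} $j(X)\in\{b^3,b^6\}$. Each constraint has one of the forms
\[
X=uu^T,\qquad X+Y=Z,\qquad PX=Z,\qquad XP=Z,\qquad X\circ Y=Z,\qquad XY=Z .
\]
Here $u$ is a given Boolean vector. The \emph{constant} $P$ is a given integer matrix with $|P|\le2^{b^6}$ and at most $b$ nonzero entries in each row and column.
\begin{itemize}
\item A \emph{product system} has no constraint $X\circ Y=Z$.
\item An \emph{entrywise system} has no constraint $XY=Z$. Each of its constants is diagonal, or a permutation matrix, or of the form $\Pi\otimes I_{N/b}$ with $\Pi$ of order $b$. The last kind multiplies only on the left.
\end{itemize}
A sequence of systems, one for each $n$, \emph{encodes} a unary language $L$ if the following hold.
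\begin{description}
\item[Completeness:] If $1^n\in L$, there is a solution with $|X|\le2^{j(X)}$ for all $X$. We call it a \emph{witness}.
\item[Soundness:] If $1^n\notin L$, there is no solution with $|X|\le2^{j(X)+b}$ for all $X$.
\end{description}
\end{definition}

The next theorem is proved in Sections~\ref{sec:construct} and~\ref{sec:final}.

\begin{theorem}\label{thm:systems}
Let $L$ be a unary language, and let $b=b(n)$ be a power of $8$, computable in time $\poly(n)$, with $n^2\le b\le2^{o(n)}$.
\begin{enumerate}
\item If $L\in\NTIME(2^n)$, then $L$ is encoded by entrywise systems with $n^{O(1)}$ constraints and $N^2\le2^nn^{O(1)}/b$.
\item If a product machine accepts $L$ in time $O(2^n)$, then $L$ is encoded by product systems with $2^{O(\sqrt n)}$ constraints and $N^2\le2^{n+O(\sqrt n)}/b^{2/3}$.
\end{enumerate}
The hidden constants do not depend on $b$. In both cases $N=2^{n/2-o(n)}$ is a power of two, and the system can be written down in time $N^{1+o(1)}$.
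\end{theorem}

\subsection{Requests}

We will decompose many matrices, each depending on the earlier decompositions. An $\FNP$-machine cannot test which of them is rigid, so we put that information into the input length.

Fix functions $\Delta(m)$ and $\rho(m)$ on powers of two, with integer parts computable in time $\poly(m)$. A \emph{request} is a matrix $M\in\F_2^{m\times m}$. An \emph{answer} is a matrix of rank at most $\rho(m)$ within distance $\Delta(m)$ of $M$. A \emph{prover} is a deterministic algorithm that receives $n$ and a witness, runs in time $2^{O(n)}$, and makes $Q=Q(n)$ requests. It receives the answer to each request before continuing. The order $m=m(n,i)$ of request $i$ must be a power of two, computable from $n$ and $i$ in time $2^{O(n)}$, with
\begin{equation}\label{eq:schedule}
m\ge2^{n/10}\qquad\text{and}\qquad m\ge(Q+1)(10\log m+1).
\end{equation}

\begin{lemma}\label{lem:requests}
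For every prover, at least one of the following holds.
\begin{enumerate}
\item For all large $n$ with $1^n\in L$, there are a witness and a run in which all requests are answered.
\item For infinitely many $N'$, an $\FNP$-machine outputs an $N'\times N'$ matrix whose top-left $m\times m$ corner is $(\Delta(m),\rho(m))$-rigid, where $m$ is the largest power of two not exceeding $N'$.
\end{enumerate}
\end{lemma}

\begin{proof}
On input $1^{N'}$, the machine writes $N'=m+i(10\log m+1)+n$ with $0\le n\le10\log m$. It rejects unless $1\le i\le Q(n)$ and $m(n,i)=m$. It guesses and verifies a witness and answers to the first $i-1$ requests. It then outputs request $i$, padded with zeros. This takes polynomial time.

Suppose that $1^n\in L$ and that no run has all its requests answered. Let $i$ be the largest index of a request reached in any run, on any witness. Then request $i$ has no answer in any run that reaches it. By \eqref{eq:schedule}, the pair $(n,i)$ is encoded by some $N'$, and every output on $1^{N'}$ has a rigid corner. Different values of $n$ give different $N'$.
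\end{proof}

\section{From product systems to rigid matrices}\label{sec:high}

We now prove Theorem~\ref{thm:main}. Take $L$ from Lemma~\ref{lem:hier} and its product systems from Theorem~\ref{thm:systems}, with
\[
b=8^{c_1\lceil\sqrt n\rceil},\qquad K=b^{30},
\]
where the integer $c_1$ is a large constant. In particular, there are at most $b$ constraints, and $K=N^{o(1)}$. Put
\[
\kappa(m)=2^{c_2\lceil\sqrt{\log m}\rceil},\qquad \Delta(m)=\frac{m^{3/2}}{3\kappa(m)^3},\qquad \rho(m)=\frac m{3\kappa(m)},
\]
with the integer $c_2$ so large that $\kappa(m)\ge K$ for $m\ge\sqrt N$. With these functions, the second alternative of Lemma~\ref{lem:requests} implies Theorem~\ref{thm:main}. We describe a prover for which the first alternative is impossible.

\subsection{Compressing a witness}

Let $M$ be a request of order $m\ge\sqrt N$ that has an answer. At most $m/(3K)$ rows, and at most $m/(3K)$ columns, contain more than $\sqrt m/K^2$ changes. Moving these into the low-rank part gives
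\begin{equation}\label{eq:answer}
M=E+UV\qquad\text{over }\F_2,
\end{equation}
where $U$ is $m\times(m/K)$, and $E$ has at most $\sqrt m/K^2$ ones in each row and column.

We need to multiply sparse matrices by the factors $U$ and $V$. Further requests make these factors sparse as well.

\begin{lemma}\label{lem:factor}
Given $M\in\F_2^{N\times N}$, a prover can make at most $5\sqrt N/K$ requests, of orders at least $K\sqrt N$ that do not depend on $M$, and write
\[
M=E+SCT^T\qquad\text{over }\F_2 .
\]
Here $E$ has at most $\sqrt N/K^2$ ones in each row and column. The matrices $S$ and $T$ have at most $bN/K$ columns, and at most $2K\sqrt N$ ones in each row.
\end{lemma}

\begin{proof}
Request $M$ to obtain $M=E+UV$. Put $m_i=N/K^i$ and $U_0=U$. We construct matrices $U_i$ of size $N\times(N/K)$ that are block diagonal, with blocks of size $m_i\times m_{i+1}$.

As long as $m_{i+1}>K\sqrt N$, cut the blocks of $U_i$ into squares of order $m_{i+1}$, and request all $N/m_{i+1}$ squares. Apply \eqref{eq:answer} to each, and let $U_{i+1}$ be the block diagonal matrix of the left factors. Then
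\[
U_i=S_i+U_{i+1}V_i
\]
for some $V_i$, where $S_i$ has at most $\sqrt N$ ones per row. The process stops at an index $\ell\le\log N$, and $U_\ell$ has at most $K\sqrt N$ ones per row. By substitution, $U=SQ_1$ for some $Q_1$, where
\[
S=[\,S_0\mid\cdots\mid S_{\ell-1}\mid U_\ell\,].
\]
In the same way $V^T=TQ_2$, and we take $C=Q_1Q_2^T$. The number of requests is bounded by a geometric series.
\end{proof}

Put $w=N/b^{22}$. An \emph{atom} is an $N\times N$ integer matrix given in one of three forms.
\begin{description}
\item[Sparse:] A list of the nonzero entries of a matrix $E$ with $|E|\le2^{b^7}$, at most $b^7\sqrt N/K^2$ in each row and column.
\item[Low-rank:] $SCT^T$, where $|C|\le2^{b^7}$, and $S,T\in\{0,1\}^{N\times w}$ have at most $2b^7K\sqrt N$ ones per row.
\item[Dense:] $2^jH$, where $j\le b^7$ and $|H|\le2N^2$.
\end{description}
Transposes of atoms are atoms. So are the constants of the system and the matrices $uu^T$. A \emph{$j$-representation} of $X$ is a sum of three atoms
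\[
X=E+SCT^T+2^jH\qquad\text{with }|E|,|C|\le2^j .
\]
Since $|SCT^T|\le N^2|C|$, any matrix with a $j$-representation satisfies $|X|\le2^{j+b}$.

\begin{lemma}\label{lem:lift}
If $j\le b^7$ and $|X|\le2^j$, then $j$ applications of Lemma~\ref{lem:factor} give a $j$-representation of $X$.
\end{lemma}

\begin{proof}
Put $X_0=X$. For $0\le t<j$, apply Lemma~\ref{lem:factor} to $X_t\bmod2$. Read the four resulting matrices as Boolean integer matrices, and let
\[
Y_t=E_t+S_tC_tT_t^T,\qquad X_{t+1}=(X_t-Y_t)/2 .
\]
Then $X_{t+1}$ is an integer matrix and $|Y_t|\le N^2$. Hence
\[
X=\sum_{t<j}2^tY_t+2^jX_j,\qquad |X_j|\le1+N^2 .
\]
Take $E=\sum_t2^tE_t$ and $H=X_j$. Form $S$ and $T$ by concatenating the $S_t$ and the $T_t$, and let $C$ be block diagonal with blocks $2^tC_t$. The width is at most $b^8N/K=w$.
\end{proof}

\subsection{Checking a compressed witness}

Call a computation \emph{cheap} if it takes time $N^2\poly(n)$, given the results of $\poly(n)$ integer products of Boolean matrices of order $N$. The exponents here must not depend on $b$. Call a matrix \emph{small} if it is $N\times N$ with $O(\log N)$-bit entries. Call it \emph{thin} if it has $w$ columns, at most $N$ rows, and $O(b^7)$-bit entries.

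Products of the forms
\[
\text{small}\cdot\text{small},\qquad\text{small}\cdot\text{thin},\qquad\text{thin}^T\cdot\text{thin}
\]
are cheap. Indeed, split each factor by signs and binary digits. A small matrix becomes $O(\log N)$ Boolean matrices. A thin matrix becomes $O(b^7)$ Boolean matrices, which fit side by side in a single matrix of order $N$. The cost of recombining the digits, and of inner products between thin matrices, is within the bound because $Nwb^{14}\le N^2/b^8$.

\begin{lemma}\label{lem:traces}
For atoms $A_1,A_2,A_3$, the numbers $\tr(A_1A_2A_3)$ and $\|A_1A_2\|^2$ can be computed cheaply.
\end{lemma}

\begin{proof}
We keep the scalars $2^j$ of dense atoms aside, and begin with two observations.

First, the product of two sparse atoms can be listed explicitly. This takes at most $N^2b^{14}/K^4$ operations on $O(b^7)$-bit numbers. The product of two dense atoms is a cheap small matrix.

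Second, let $S$ be an outer factor of a low-rank atom, and let $A$ be any atom. Then $AS$ is thin and cheap. If $A$ is sparse, direct multiplication takes at most
\[
N\cdot\frac{b^7\sqrt N}{K^2}\cdot2b^7K\sqrt N=\frac{2N^2}{b^{16}}
\]
additions of $O(b^7)$-bit numbers. If $A$ is dense, this is a product of a small and a thin matrix. If $A=S_1C_1T_1^T$, we compute $S_1(C_1(T_1^TS))$, padding $S_1$ to a small matrix.

Now consider the trace. If some atom is low-rank, rotate so that $A_3=SCT^T$, and use
\[
\tr(A_1A_2A_3)=\tr\bigl((A_1^TT)^T(A_2S)\,C\bigr).
\]
Otherwise two of the atoms are of the same kind, and they are adjacent after a rotation. Multiply them. What remains is an inner product of two matrices, each of which is small or given by a short list, and we compute it directly.

For the norm, if some atom is low-rank, we may transpose so that $A_2=SCT^T$. Then
\[
\|A_1A_2\|^2=\tr\bigl(C^T(A_1S)^T(A_1S)\,C\,(T^TT)\bigr).
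\]
Otherwise $\|A_1A_2\|^2=\ip{A_1^TA_1}{A_2A_2^T}$, and the first observation applies to both sides.
\end{proof}

The identity matrix is an atom, so inner products of atoms are cheap as well. Expanding the squared norm of the difference of the two sides, we can therefore cheaply test any equation
\begin{equation}\label{eq:test}
A_1A_2=\text{a signed sum of $O(1)$ atoms}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The prover first finds a $j(X)$-representation of every variable $X$ in the witness. For each constraint $XY=Z$, it then multiplies each atom of $X$ by each atom of $Y$, and finds $b^7$-representations of the nine products. It treats constraints $PX=Z$ and $XP=Z$ in the same way, with $P$ as a single atom. This takes $O(b^8\sqrt N/K)$ requests, each of order at least $K\sqrt N$, so \eqref{eq:schedule} holds.

Suppose that the first alternative of Lemma~\ref{lem:requests} holds. We construct a product machine for $L$. It guesses all the representations above. It tests that each product of two atoms equals its guessed representation, and that these representations add up to the corresponding $Z$. It also tests the constraints $X+Y=Z$ and $X=uu^T$. There are $2^{O(\sqrt n)}$ tests, all of the form \eqref{eq:test}.

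Together they need $2^{O(\sqrt n)}$ Boolean matrix products. The machine guesses their results, and finally writes all of them as one block diagonal triple. Its running time is
\[
N^2\cdot2^{O(\sqrt n)}\le2^{n+O(\sqrt n)}/b^{2/3}\le2^{n-\sqrt n}
\]
for large $c_1$, since the hidden constants do not depend on $b$.

If $1^n\in L$ and $n$ is large, the prover's representations pass all tests. Conversely, an accepting path yields a solution with $|X|\le2^{j(X)+b}$, so $1^n\in L$ by soundness. After hard-wiring finitely many inputs, we contradict Lemma~\ref{lem:hier}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Choose a rational $\gamma\in(1,1/\alpha)$ close to $1/\alpha$. Take a matrix of order $m$ from Theorem~\ref{thm:main}, and replace each entry by a constant block of order $g=\lceil m^{\gamma-1}\rceil$. The new order $N=mg$ determines $m$. Selecting one random row and column from each group shows that the new matrix is $(g^2m^{3/2-o(1)},m^{1-o(1)})$-rigid. This proves the first claim.

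For the second, let the matrix be $(\Delta,\rho)$-rigid, and let a circuit of depth $d$ compute it with $W$ wires. At most $\rho$ gates have fan-in above $W/\rho$. Removing them subtracts a matrix of rank at most $\rho$, and leaves each output depending on at most $(W/\rho)^d$ inputs. Hence $N(W/\rho)^d>\Delta$.
\end{proof}

\section{From entrywise systems to rigid matrices}\label{sec:dense}

We next prove Theorem~\ref{thm:dense}. We use the following form of Coppersmith's algorithm.

\begin{fact}[\cite{Cop}; see also \cite{Wil14}]\label{fact:cop}
An $N\times N$ and an $N\times N^{0.1}$ integer matrix with $O(\log N)$-bit entries can be multiplied in time $N^2\polylog N$.\footnote{The usual statement multiplies an $N\times N^{0.1}$ matrix by an $N^{0.1}\times N$ matrix. It gives a bilinear straight-line program, which we run modulo a prime of size $\poly(N)$. Transposing that program gives the shape stated here.}
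\end{fact}

\subsection{Polynomial rank}

\begin{lemma}\label{lem:polyrank}
For some integer $a\ge1$, the second alternative of Lemma~\ref{lem:requests} holds with $\Delta(m)=m^2/\log^am$ and $\rho(m)=m^{1/200}$.
\end{lemma}

\begin{proof}
Take a unary $L\in\NTIME(2^n)\setminus\NTIME(O(2^n/n))$ and its entrywise systems. Let $b$ be the least power of $8$ above $n^{c_1}$, for a large constant $c_1$, and let $a$ be much larger than $c_1$. Put $r=\lceil N^{0.015}\rceil$. Index the rows by $(p,x')\in[b]\times[N/b]$. A \emph{fiber} consists of the $b$ entries that share $x'$ and the column.

\paragraph{Approximating on a given set.}
Given $M\in\F_2^{N\times N}$ and a set $G$ of fibers, one request yields a matrix of rank at most $r$ that agrees with $M$ on all but a $1/(2b^6)$ fraction of $G$. To see this, take a field $\F$ of characteristic two with $4\log^2N\le|\F|<8\log^2N$, and a subset $I\subset\F$ of size $\log N$. Embed $[N]$ in $I^v$, where $v=\lceil\log N/\log\log N\rceil$. Extend $M$ to a polynomial on $\F^v\times\F^v$ with individual degrees below $|I|$. Apply to its values an $\F_2$-linear map $\F\to\F_2$ that sends $1$ to $1$.

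The resulting matrix $\widehat M$ has order between $N$ and $N^3$. A univariate polynomial of degree below $|\F|-1$ sums to zero over $\F$, so
\[
M(x,y)=\sum_{\lambda,\lambda'\in\F\setminus\{0\}}\widehat M(x+\lambda\omega,\;y+\lambda'\omega')\qquad\text{for all }\omega,\omega'\in\F^v .
\]
Request $\widehat M$, and substitute the answer in this formula. For fixed $\omega,\omega'$ the result has rank at most $r$. For random $\omega,\omega'$ every queried entry is uniform, so a given fiber contains an error with probability at most $64b\log^{4-a}N\le1/(2b^6)$. The prover finds a good pair by trying all of them.

\paragraph{Compressing a witness.}
Let $X$ be a variable of length $j$. Lift it as in Lemma~\ref{lem:lift}, using Boolean factorizations of the approximations just described. At each digit, discard the fibers of $G$ on which the approximation errs, and put zeros there in later residual matrices. After $j$ digits we have a factored integer matrix $R$, with inner dimension $jr$, that is congruent to $X$ modulo $2^j$ on at least half of $G$.

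Start with all fibers, and repeat on those not yet covered. After $2\log N+1$ rounds,
\begin{equation}\label{eq:masked}
X=\sum_{i=1}^{2\log N+1}M_i\circ(U_iV_i)+2^jH .
\end{equation}
Here the masks $M_i$ are Boolean and constant on fibers, $U_i$ is Boolean with $jr$ columns, $|V_i|\le2^j$, and $|H|\le N$. Any expression of this form has $|X|\le2^{j+b}$. The prover makes $\poly(n)$ requests, so \eqref{eq:schedule} holds.

\paragraph{Checking a compressed witness.}
Suppose that all requests can be answered. A nondeterministic machine guesses \eqref{eq:masked} for every variable. Each variable is then a sum of $O(n)$ \emph{terms} $H\circ R$, where $H$ has $O(\log N)$-bit entries and $R$ is a factored matrix. Here we write $2^jH=H\circ(2^jJ)$.

The entrywise product of two terms is a term, and the inner dimensions multiply. Multiplying a term by a diagonal or permutation matrix also gives a term. So for every constraint without a constant $\Pi\otimes I$, the squared norm of the difference of its sides is a sum of $O(n^4)$ numbers $\ip H{UV}$. The inner dimension is at most $(b^6r)^4$, and $U,V$ have $O(b^6)$-bit entries. We have $\ip H{UV}=\ip{HV^T}U$, and the binary digits of $V^T$ occupy at most $N^{0.1}$ columns. Thus Fact~\ref{fact:cop} computes each number in time $N^2\polylog N$.

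It remains to test $PX=Z$ with $P=\Pi\otimes I$. If a mask $M$ is constant on fibers, then $P(M\circ R)=M\circ PR$, and likewise for $P^T$. Hence
\[
PX-Z=W+2^jPH-2^{j'}H',
\]
where $W$ is a sum of $O(n)$ terms whose masks are constant on fibers. We compute $\|W\|^2$, $\ip W{H'}$ and $\ip W{PH}=\ip{P^TW}H$ as before. The remaining quantity $\|2^jPH-2^{j'}H'\|^2$ is a known linear combination of inner products among the $2b$ slices of $H$ and $H'$ obtained by fixing $p$. The slices have length $N^2/b$. Their Gram matrix takes $O(N^2/b^2)$ matrix products of order $2b$, and hence time $N^2b^{0.81}\poly(n)$ by Strassen's algorithm.

The total time is $N^2b^{0.81}n^{O(1)}\le2^nn^{O(1)}/b^{0.19}$, with exponents independent of $b$. For large $c_1$ this is $O(2^n/n)$. By completeness and soundness the machine accepts $L$, a contradiction.
\end{proof}

\subsection{Amplifying the distance}

In this subsection, ``$\delta$-close'' refers to the fraction of differing entries.

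\begin{lemma}\label{lem:amp}
From $M\in\F_2^{m\times m}$ with $m=2^k$, one can compute in polynomial time a matrix $M^+$ of order $m^3$ with the following property. If $M^+$ is $\delta$-close to rank $\rho$, then for all $\theta\ge2\delta$ and odd $t$, the matrix $M$ is
\[
\Bigl(\frac{4\delta}{k\theta^2}+(8\theta)^{t/2}\Bigr)\text{-close to rank }(2\rho+1)^t .
\]
\end{lemma}

\begin{proof}
Index the rows and columns of $M$ by $\F_{2^k}$, and fix distinct field elements $\lambda_1,\dots,\lambda_k$. A \emph{line} $\ell=(x,x',y,y')$ has the points $p_i=(x+\lambda_ix',y+\lambda_iy')$. These are uniform and pairwise independent when $\ell$ is random. For $\sigma,\sigma'\in\F_2^k$, define
\[
M^+\bigl((x,x',\sigma'),(y,y',\sigma)\bigr)=\sum_{i=1}^k\sigma_iM(p_i).
\]
Take an approximation of rank $\rho$, and fix the dummy index $\sigma'$ on which it errs least. Let $e(\ell)$ be its error rate over $\sigma$, so that $\E e\le\delta$.

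Let $B$ be the set of points $p$ with $\E_{i,\ell}[e(\ell)\mid p_i=p]>\theta$, and let $\beta$ be its density. The fraction of the points of a random line that lie in $B$ has mean $\beta$ and variance at most $\beta/k$. By Cauchy--Schwarz,
\[
\beta\theta\le\beta\delta+\sqrt{\delta\beta/k},\qquad\text{so}\qquad\beta\le4\delta/(k\theta^2).
\]

Choose $i,x',y',\sigma$ at random. Estimate $M(p)$ by taking the line with $p_i=p$, and adding the approximation's values at $\sigma$ and at $\sigma$ with bit $i$ flipped. These estimates form a matrix of rank at most $2\rho$, which errs at each $p\notin B$ with probability at most $2\theta$. The majority of $t$ independent such matrices errs there with probability at most $(8\theta)^{t/2}$. Writing majority as a multilinear polynomial bounds its rank by $(2\rho+1)^t$. Some choice achieves the expected error.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
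Call a family of matrices of orders $m=2^k$ \emph{$a$-good} if they are $(k^{-a}m^2,m^{\Omega(1)})$-rigid. Lemma~\ref{lem:polyrank} supplies such a family for an integer $a$. If $a\ge1$ and $M$ is $a$-good, then $M^+$ is $(a-\frac14)$-good. This follows from Lemma~\ref{lem:amp} with $\delta=k^{1/4-a}$, $\theta=k^{-1/4}$ and a constant $t\ge8a+8$. After a constant number of steps we have a $1$-good matrix $M$.

Apply the construction once more. For $k^{-2}\le\delta\le2^{-18}$, take $\theta=\delta^{1/3}$ and a suitable $t=O(\log k/\log(1/\delta))$. Both error terms in Lemma~\ref{lem:amp} are then at most $1/(2k)$. So $M^+$ is not $\delta$-close to rank $2^{\Omega(k\log(1/\delta)/\log k)}$.

Suppose that we used $u$ steps in all. On input $1^N$ with $N=(N')^{3^u}$, run the machine of Lemma~\ref{lem:polyrank} on $1^{N'}$, transform the corner of its output, and pad with zeros. Padding changes relative distances by a constant factor, which we absorb in $c$ and $\delta_0$.
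\end{proof}

\section{From computations to matrix systems}\label{sec:construct}

In this section we prove part 1 of Theorem~\ref{thm:systems}. For product machines we obtain a system with both kinds of product, which Section~\ref{sec:final} converts to a product system. We use two standard facts.

\begin{fact}[Efficient Cook--Levin theorem \cite{FLMV}]\label{fact:CL}
Let a nondeterministic multitape machine run in time $T$ on inputs of length $\ell\le T$. There is a 3-CNF with $T\polylog T$ variables and clauses whose satisfying assignments, restricted to the first $\ell$ variables, are exactly the accepted inputs. Each clause can be computed from its index, $\ell$ and $T$ in time $\polylog T$.
\end{fact}

\begin{fact}[\cite{Ben}]\label{fact:benes}
Every permutation of $\{0,1\}^s$ is a composition of $2s-1$ layers with the fixed directions $1,\dots,s,\dots,1$. A layer with direction $i$ exchanges some of the pairs of points that differ only in coordinate $i$.
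\end{fact}

\subsection{Boolean arrays}

An \emph{array} is an unknown function $f\colon\{0,1\}^s\to\{0,1\}$. Write $z^{(i)}$ for $z$ with bit $i$ flipped. We allow three kinds of constraint, each imposed for all $z$:
\begin{equation}\label{eq:arrays}
f(z)=z_i,\qquad f(z)=1-g(z)g'(z),\qquad f(z)=g(z^{(i)}).
\end{equation}
With $\poly(s)$ arrays and constraints we can express each of the following.

\paragraph{Local conditions.}
Any condition on $z$ and the array values at $z$ that has a circuit of size $\poly(s)$ can be imposed, using one array per NAND gate.

\paragraph{Rearrangements.}
A group of arrays is a list of records, and doubling the number of arrays gives lists of length $2^{s+1}$. We can require one list to be a rearrangement of another. For each layer in Fact~\ref{fact:benes}, introduce a switch array $c$ with $c(z)=c(z^{(i)})$, and a new list. The new record at $z$ must be the old record at $z$ or at $z^{(i)}$, according to $c(z)$.

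\paragraph{Lookups.}
Let $v\colon\{0,1\}^s\to\{0,1\}^s$ have a circuit of size $\poly(s)$. We can require $f(z)=g(v(z))$. List all the pairs $(z,g(z))$ and $(v(z),f(z))$, and introduce a rearrangement of this list. Tag each of its records with its position, and introduce a second rearrangement in which each position holds the record tagged with the next position, cyclically. Local conditions now say that the first rearrangement is sorted by key, and that neighbours with equal keys have equal values.

\medskip
Apply Fact~\ref{fact:CL}, fixing the inputs that specify $n$ and $b$. One array holds the assignment, and three lookups and a local condition check all the clauses. Write
\[
z=(a,x,y)\in[b]\times[N]\times[N].
\]
For $L\in\NTIME(2^n)$, we obtain $\poly(n)$ constraints with $bN^2=2^n\poly(n)$, which are satisfiable if and only if $1^n\in L$.

For a product machine, pad the final triple $A,B,C$ to order $2^{n/2+O(1)}$, a power of two. Cut each matrix into a $b^{1/3}\times b^{1/3}$ grid of blocks, and identify $a\in[b]$ with a triple $(i,k,l)$ of block indices. Apply Fact~\ref{fact:CL} to a machine whose input consists of matrices $A_a,B_a,C_a$ for all $a$. It simulates the product machine and checks that
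\[
A_a=A_{ik},\qquad B_a=B_{kl},\qquad C_{il}=\sum_kC_{(i,k,l)} .
\]
This takes time $b^{1/3}2^n\poly(n)$, so we can take $N^2=2^n\poly(n)/b^{2/3}$. Lookups copy the input, padded with zeros, into arrays $f_A,f_B$ and arrays $f_t$ for the binary digits of the $C_a$. We add a single further constraint, saying that $A_aB_a=C_a$:
\begin{equation}\label{eq:product}
\sum_{x''}f_A(a,x,x'')f_B(a,x'',y)=\sum_{t=0}^{\log N}2^tf_t(a,x,y)\qquad\text{for all }a,x,y .
\end{equation}
Again the constraints are satisfiable if and only if $1^n\in L$.

\subsection{Packing}

Let $\pi_1,\dots,\pi_b$ be the first $b$ primes, and put
\[
q_a=\pi_a^{b},\qquad q'_a=\pi_a^{b^4},\qquad Q=\prod_aq_a,\qquad Q'=\prod_aq'_a .
\]
Let $e_a\in[0,Q)$ be $1$ modulo $q_a$ and $0$ modulo the other factors. Define $e'_a\in[0,Q')$ in the same way. We have $bQ\le2^{b^3}$ and $\log Q'=O(b^5\log b)$.

For each array $f$, introduce a variable $F$ of length $b^3$, with intended value
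\[
F(x,y)=\sum_af(a,x,y)\,e_a .
\]
All other variables have length $b^6$, and their intended values will have $O(b^5\log b)$ bits. We write congruences using quotient variables, and compound expressions using intermediate variables.

Impose $F\circ F\equiv F\pmod Q$. The only idempotents modulo a prime power are $0$ and $1$. So every solution defines an array, namely $f(a,x,y)=F(x,y)\bmod q_a$.

Most constraints now translate directly into congruences modulo $Q$.
\begin{itemize}
\item $f(z)=z_i$ becomes $F\equiv DJ$ or $F\equiv JD$, for a diagonal constant $D$.
\item $f=1-gg'$ becomes $F+G\circ G'\equiv J$.
\item A flip in $x$ or $y$ becomes $F\equiv PG$ or $F\equiv GP$, for a permutation matrix $P$.
\item Constraint \eqref{eq:product} becomes $F_AF_B\equiv\sum_t2^tF_t$. This is sound because both sides of \eqref{eq:product} lie in $[0,2N)$ and $q_a>2N$.
\end{itemize}

It remains to express $g(\sigma(a),x,y)=f(a,x,y)$, where $\sigma$ flips one bit of $a$. Write $x=(p,x')\in[b]\times[N/b]$. Introduce a variable $W$ that packs along $p$, with intended value
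\[
W((a,x'),y)=\sum_pf(a,(p,x'),y)\,e'_p .
\]
Impose, modulo $Q'$, that $W\circ W\equiv W$ and that for all $x',y$,
\begin{align}
\sum_pe'_p\,F((p,x'),y)&\equiv\sum_ae_a\,W((a,x'),y),\label{eq:swap1}\\
\sum_pe'_p\,G((p,x'),y)&\equiv\sum_ae_{\sigma(a)}\,W((a,x'),y).\label{eq:swap2}
\end{align}
Each side is a left multiplication by a constant $\Pi\otimes I_{N/b}$, where all rows of $\Pi$ are equal. The intended values satisfy these conditions.

Conversely, take a solution with $|F|,|G|\le2^{b^3+b}$. Fix $p,x',y$, and let $w_a\in\{0,1\}$ be $W((a,x'),y)\bmod q'_p$. By \eqref{eq:swap1},
\[
F((p,x'),y)\equiv\sum_ae_aw_a\pmod{q'_p}.
\]
The two sides differ by less than $2^{b^4}\le q'_p$, so they are equal. Reducing modulo $q_a$ gives $f(a,(p,x'),y)=w_a$. In the same way, \eqref{eq:swap2} gives $g(\sigma(a),(p,x'),y)=w_a$, as required.

Thus the system encodes $L$. It has $\poly(n)$ constraints, independently of $b$, and its constants can be listed in time $N\poly(b)$. Without \eqref{eq:product} it is an entrywise system. This proves part 1 of Theorem~\ref{thm:systems}.

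\section{Obtaining the product system}\label{sec:final}

To prove part 2, we remove the constraints $X\circ Y=Z$. Put $d=\lceil\sqrt{\log N}\rceil$ and $q=2^d$. Embed $[N]$ in the box $\{0,\dots,q-1\}^d$, and enlarge the index set to $\Z_{2q}^d$. The order becomes
\[
(2q)^d=N\cdot2^{O(\sqrt n)} .
\]
Extend the constants and the vectors $u$ by zeros. Force each old variable to vanish outside $[N]\times[N]$ by the equation $DXD=X$, where $D$ is the diagonal projection onto $[N]$.

For $0\le h\le dq^2$, let $X^{[h]}$ keep the entries $(x,y)$ of $X$ for which $x$ and $y$ lie in the box and $\|x-y\|^2=h$, and let it be zero elsewhere. Define also
\[
X^{\to}(x,z)=X(x,z-x),\qquad Y^{\downarrow}(z,y)=Y(z-y,y).
\]

\begin{lemma}\label{lem:behrend}
If $X$ and $Y$ are supported on pairs of points of the box, then
\[
X\circ Y=\sum_{h=0}^{dq^2}\Bigl((X^{[h]})^{\to}\,(Y^{[h]})^{\downarrow}\Bigr)^{[h]} .
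\]
\end{lemma}

\begin{proof}
Fix $x,y$ in the box, and let $h=\|x-y\|^2$. Only this value of $h$ contributes at $(x,y)$. Its contribution is the sum of $X(x,y_1)Y(x_1,y)$ over points $x_1,y_1$ of the box with
\[
x+y_1=x_1+y,\qquad\|x-y_1\|^2=\|x_1-y\|^2=h .
\]
The first equation holds over the integers, since all its coordinates are below $2q$. Write $y_1=y+v$ and $x_1=x+v$. The parallelogram law gives $2\|x-y\|^2+2\|v\|^2=2h$, so $v=0$.
\end{proof}

Each operation in Lemma~\ref{lem:behrend} can be carried out one coordinate at a time. Let $D_{i,\alpha}$ be the diagonal projection onto the points whose $i$-th coordinate is $\alpha$. Put $X_{0,0}=X$, let $X_{0,h}=0$ for $h\ne0$, and define
\[
X_{i,h}=\sum_{0\le\alpha,\beta<q}D_{i,\alpha}\,X_{i-1,\,h-(\alpha-\beta)^2}\,D_{i,\beta},
\]
omitting terms with a negative index. Then $X^{[h]}=X_{d,h}$. To obtain $X^\to$, apply the maps $X\mapsto\sum_\alpha D_{i,\alpha}XT_{i,\alpha}$ for $i=1,\dots,d$, where the permutation matrix $T_{i,\alpha}$ shifts the $i$-th coordinate of the column by $\alpha$. The matrix $Y^\downarrow$ is obtained symmetrically.

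So each entrywise product is replaced by $\poly(d,q)=2^{O(\sqrt n)}$ constraints of the permitted kinds. The new variables are determined by $X$ and $Y$, and their intended values still have $O(b^5\log b)$ bits. Completeness and soundness are therefore preserved. The resulting product system has $2^{O(\sqrt n)}$ constraints, and the square of its order is at most $2^{n+O(\sqrt n)}/b^{2/3}$. This completes the proof of Theorem~\ref{thm:systems}.\qed

\end{document}
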